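\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\gen{\operatorname{gen}}
\def\T{\mathcal{T}}
\def\df#1{{\emph{#1}}}

\begin{document}

\begin{frontmatter}

\title{The orientable genus of graphs in a fixed nonorientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graphs drawn in a fixed nonorientable surface can have arbitrarily large orientable genus. Exact polynomial-time algorithms for their genus have been available only for the projective plane and the Klein bottle. It is shown that, in every fixed surface, an optimal orientable embedding is obtained by twisting the graph along a bounded number of shortest curves and solving a problem of bounded genus. Consequently, the genus of graphs of bounded Euler genus can be computed in polynomial time. This answers a question that goes back to Fiedler, Huneke, Richter and Robertson, and to Robertson and Thomas.
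\end{abstract}

\end{frontmatter}

\section{Introduction}

The \df{genus} $\gamma(G)$ of a graph $G$ is the least number of handles of an orientable surface in which $G$ embeds. Its \df{Euler genus} is the least value of $2-\chi(\Sigma)$ over all surfaces $\Sigma$, orientable or not, in which it embeds. Computing the genus is NP-hard \cite{thomassen}, even for graphs that become planar after deleting one vertex \cite{mohar-apex}. Embeddability in a fixed surface can be tested in linear time \cite{mohar-linear}. This does not determine the genus of graphs of bounded Euler genus, since already the graphs in the projective plane have unbounded genus \cite{aby}.

Fiedler, Huneke, Richter and Robertson \cite{fhrr} proved that the genus of a projective-planar graph is essentially half of its face-width. Robertson and Thomas \cite{rt} found a formula, and a polynomial-time algorithm, for graphs in the Klein bottle of face-width at least four. These papers lead to the question whether the genus can be computed in polynomial time for graphs in any fixed nonorientable surface; see the survey \cite{mohar-survey}. A general formula conjectured in \cite{rt} was disproved and replaced by another one in \cite{mohar-98}. Mohar and Schrijver \cite{mohar-schrijver} showed that both formulas are correct up to an additive error $O(h^2)$, where $h$ is the Euler genus of the surface. To our knowledge, the exact problem has remained open for every $h\ge3$.

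We answer the question affirmatively for all $h$, with no assumption on the face-width (Theorem~\ref{th-algorithm}). The algorithm rests on an exact formula (Theorem~\ref{th-formula}). The degree of the polynomial is $2^{O(h^2)}$, and we do not know whether it can be made independent of $h$.

The method has parallels in the classification of cascades by Mohar and \v{S}koda \cite{mohar-skoda}. They use disjoint K-graphs, whose bridges force noncontractible cycles, to bound the genus of a critical graph from below. They then fix a planar base and examine how its bridges can be placed. We work with a different critical object, a minimal set of cuts that turns the given embedding into an optimal orientable one. Their first step resembles Lemma~\ref{lm-rims} and the second resembles Lemma~\ref{lm-strip}. Counting the faces of one embedding that are noncontractible in another is a familiar device \cite{mohar-robertson,seymour-thomas}. Twisting along curves that block all one-sided curves comes from \cite{fhrr,rt}, and our exchange arguments for shortest homologous cycles are of a standard kind (cf.\ \cite{cen}).

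\section{Preliminaries}

For background on embeddings see \cite{mohar-book}. Graphs may have parallel edges, and all embeddings are piecewise linear. We write $|P|$ for the number of edges of a subgraph $P$. Homology is taken over $\mathbb Z_2$, so a surface of Euler genus $h$ has first homology of dimension $h$. Constants hidden in $O(\cdot)$ are absolute.

\begin{theorem}[Mohar \cite{mohar-linear}]
\label{th-mohar}
For every fixed surface there is a linear-time algorithm that embeds a given graph in this surface or decides that this is impossible.
\end{theorem}

The following facts are standard (see \cite[Chapter~4]{mohar-book}).

\begin{lemma}
\label{lm-standard}
Let $\Sigma$ be a surface of Euler genus $h\ge1$.
\begin{enumerate}[label=\rm(\roman*)]
\item If all fundamental cycles of a spanning tree of a connected graph in $\Sigma$ are contractible, then the graph lies in an open disk.
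\item A family of pairwise disjoint noncontractible cycles has at most $h$ one-sided members. Its two-sided members can be divided into at most $3h$ classes so that each class with more than one member lies in an annulus bounded by two of its members.
\end{enumerate}
\end{lemma}

Let $X$ be a compact polyhedron in a closed orientable surface $S$. We denote by $\gen(X)$ the total genus of a regular neighborhood of $X$. This number is monotone under inclusion, and $X$ embeds in a surface of genus $\gen(X)$. If $X$ is connected and $\gen(X)$ equals the genus of $S$, then all faces of $X$ are open disks. Suppose that, near a simple closed curve in $X$, the set $X$ lies on one side of the curve only. Then we can cut $S$ along the curve and span it by a disk without increasing the genus. We call this \df{capping}.

A vertex of a graph is \df{rigid} if the cyclic order of its edges is prescribed up to reversal. For a graph with rigid vertices, $\gamma$ refers only to embeddings that respect these orders.

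\begin{lemma}
\label{lm-rigid}
For fixed $g$, one can decide in polynomial time whether a graph $H$ with rigid vertices satisfies $\gamma(H)\le g$, and find the embedding if it does.
\end{lemma}

\begin{proof}
Replace each rigid vertex of degree $d\ge4$ by a cylindrical grid with rings $R_1,\dots,R_{2g+2}$ of length $d$, and attach its edges to $R_{2g+2}$ in the prescribed order. Every admissible embedding of $H$ extends to the new graph.

Conversely, let the new graph be embedded with genus at most $g$. If the edges from $R_j$ to $R_{j+1}$ do not all leave $R_j$ on the same side, then some quadrangle between these rings has odd intersection number with $R_j$. This cannot happen for all $g+1$ odd indices $j$. Take an index where it does not happen. Delete everything inside $R_j$ and the edges of the rings outside it, and contract $R_j$ to a vertex. This recovers the rigid vertex with its prescribed order. Now apply Theorem~\ref{th-mohar}.
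\end{proof}

\section{Patterns}

From now on, $\Sigma$ is a nonorientable surface of Euler genus $h$. A \df{pattern} is a finite bipartite graph $W$ embedded in $\Sigma$, not necessarily cellularly. The nodes in its two classes are called \df{holes} and \df{joints}, and its faces are called \df{regions}.

For each hole $x$, choose a thin open disk that contains $x$ and the open edges at $x$. The closures of these disks meet only in joints. The boundary curve of the disk of $x$ is the \df{rim} of $x$. Let $X(W)$ be obtained from $\Sigma$ by removing all these disks. Thus $X(W)$ is connected and consists of the regions, viewed as bordered surfaces, glued together at the joints. The sectors of $X(W)$ around a joint are its \df{corners}. A corner is \df{detached} by removing its tip. A detached corner can always be attached again by using one new handle.

Let $\gamma(W)$ be the least genus of an orientable surface in which $X(W)$ embeds, or $\infty$ if there is none. An embedding of this genus is \df{optimal}. If $W'\subseteq W$, then $X(W)\subseteq X(W')$, and so $\gamma(W')\ge\gamma(W)$. A pattern $W$ is \df{critical} if $\gamma(W)<\infty$ and $\gamma(W')>\gamma(W)$ for every proper subgraph $W'$.

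The example to keep in mind is the \df{radial graph} $\Gamma$ of a graph $G$ cellularly embedded in $\Sigma$. Its joints are the vertices of $G$, its holes are the faces, and it has one edge for each angle of the embedding. Here $X(\Gamma)$ is $G$ with thickened edges, so $\gamma(\Gamma)=\gamma(G)$.

Menger's theorem will be used inside disks of $\Sigma$ in the following form. Any number of disjoint arcs can pass side by side through a region, so only joints can form a small cut. By planar duality, a set of joints separates two opposite sides of a disk in $X(W)$ exactly when it contains all joints of a path of $W$ connecting the other two sides.

\begin{lemma}
\label{lm-erase}
Let $W$ be a pattern and $D\subseteq\Sigma$ a closed disk. In each of the following cases $\gamma(W')\le\gamma(W)$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\partial D$ meets $W$ in at most one point, which is a node, and $W'$ is obtained by deleting the part of $W$ in the interior of $D$.
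\item $\partial D$ is a $4$-cycle of $W$, and $W'$ is obtained in the same way.
\item $\partial D$ consists of two paths $\tau,\sigma$ of $W$ with common ends, every edge at an internal node of $\tau$ lies in $D$, and $\sigma$ is a shortest path between its ends in $W\cap D$. The pattern $W'$ is obtained by deleting all nodes and edges in $D$ except those of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an optimal embedding of $X=X(W)$.

(i) If $\partial D$ misses $W$, discard the part of $X$ inside $D$ and cap $\partial D$. The same works, after enlarging $D$, if the node on $\partial D$ has no edges outside $D$. Otherwise $X(W')$ is homeomorphic to a subspace of $X$. To see this, discard the part inside $D$ and, if the node is a joint, detach one of the two corners next to $D$.

(ii) By following the rim of one of the two holes, we find an arc in $X\cap D$ between the two joints. Discard the rest of $X\cap D$ and thicken this arc.

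(iii) Let $\sigma$ have $s$ internal joints. By Menger's theorem, $X\cap D$ contains $s$ disjoint arcs from internal joints of $\tau$ to the internal joints of $\sigma$, avoiding the common ends. They occur in the same order along both paths. Discard the rest of $X\cap D$. The outer side of $\tau$ lies in a single region. Extend this region by thin fingers along the $s$ arcs. The result is homeomorphic to $X(W')$.
\end{proof}

\begin{corollary}
\label{cr-critical}
A critical pattern $W$ has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item No disk as in Lemma~\ref{lm-erase}(i) has a point of $W$ in its interior. In particular, all degrees are at least $2$.
\item There is no contractible $2$-cycle, and every contractible $4$-cycle bounds a region.
\item Suppose that paths $\tau,\sigma$ with common ends bound a disk $D$ containing every edge at the internal nodes of $\tau$. Then $|\tau|<|\sigma|$.
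\end{enumerate}
\end{corollary}

\begin{proof}
If (iii) fails, then $W\cap D$ contains a shortest path between the common ends that is different from $\tau$. One of its subpaths forms a cycle with a subpath of $\tau$, and Lemma~\ref{lm-erase}(iii) applies to the disk bounded by this cycle. This contradicts criticality. Statement (iii) excludes contractible $2$-cycles, and the rest is immediate from Lemma~\ref{lm-erase}.
\end{proof}

\section{Seams and blockages}

A \df{seam} is a path $x_0v_1x_1\dots v_mx_m$ in $W$ whose ends are holes and whose internal nodes have degree $2$. Along a seam, $X(W)$ consists of two narrow disks, its \df{sides}, glued together at $v_1,\dots,v_m$. An embedding in an oriented surface orients both sides. The seam is \df{straight} if these orientations agree across the seam in $\Sigma$, and \df{twisted} otherwise.

In a straight seam, further joints can be inserted without changing the surface. Along a twisted seam, the boundary of a regular neighborhood of $X(W)$ forms two zigzags, each following the two sides alternately. Inserting two consecutive joints lengthens the zigzags but does not change which ends they connect. The Euler characteristic of the neighborhood drops by $2$, and the number of its boundary components stays the same. Therefore:
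\begin{equation}
\label{eq-twist}
\text{inserting two consecutive joints into a twisted seam increases $\gen$ by exactly one.}
\end{equation}
To \df{shorten} a seam with $m\ge3$ joints is to replace it by a seam with $m-2$ joints along the same curve.

\begin{lemma}
\label{lm-shorten}
Let $W'$ be obtained from $W$ by shortening a seam. Then $\gamma(W)\le\gamma(W')+1$. If $W$ is critical, then the seam is twisted in every optimal embedding, $\gamma(W')=\gamma(W)-1$, and $W'$ is critical.
\end{lemma}

\begin{proof}
The inequality follows from the remarks above. Let $W$ be critical. If the seam were straight, we could cap the rim of $x_1$ and obtain $\gamma(W-x_1)\le\gamma(W)$. So it is twisted, and \eqref{eq-twist} gives $\gamma(W')=\gamma(W)-1$.

Suppose that a proper subgraph $W''$ of $W'$ has $\gamma(W'')\le\gamma(W')$. By Lemma~\ref{lm-erase}(i), we may assume that it has no nodes of degree less than $2$. Then it contains all edges of the shortened seam or none. Restoring the seam if it is present, we get a proper subgraph of $W$ of genus at most $\gamma(W')+1=\gamma(W)$, a contradiction.
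\end{proof}

A \df{blockage} in $W$ is a subgraph $Z$ with all degrees even such that a closed curve in general position crosses $Z$ an odd number of times exactly when the curve is one-sided. Adding a null-homologous cycle to a blockage, modulo $2$, gives a blockage. If $\gamma(W)<\infty$, then a blockage exists: orient every region and take the edges whose two sides disagree. Let $w(W)$ be the least number of edges in a blockage.

\begin{lemma}
\label{lm-exchange}
Let $Z$ be a blockage in $W$ with $|Z|\le w(W)+t$.
\begin{enumerate}[label=\rm(\roman*)]
\item $Z$ does not contain $h+1$ edge-disjoint paths, each of which is longer by more than $t$ than the distance in $W$ between its ends.
\item If a closed disk or annulus $D$ is bounded by cycles of $W$ of total length $b$, then $D$ contains at most $b/2+t$ edges of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each such path forms a closed walk with a shortest path between its ends. Some nonempty subfamily of these $h+1$ walks has null-homologous sum. Adding this sum to $Z$ shortens it by more than $t$.

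(ii) Each boundary cycle of $D$ contains an even number of nodes of odd degree in $Z\cap D$, because a curve parallel to it is two-sided. Hence there is a set $R$ of boundary edges such that $(Z\cap D)+R$ is a cycle modulo $2$. If $D$ is an annulus, we add one boundary cycle to $R$, if necessary, to make this cycle null-homologous. Replacing $R$ by its complement in $\partial D$, we may assume that $|R|\le b/2$. Now replace $Z\cap D$ by $R$.
\end{proof}

The \df{ball} $W[v,\rho]$ is the subgraph induced by the nodes at distance at most $\rho$ from $v$. The node $v$ is \df{$\rho$-flat} if all cycles in this ball are contractible.

\begin{lemma}
\label{lm-blockage}
Let $Z$ be a blockage with $|Z|=w(W)$, and let $\rho\ge1$.
\begin{enumerate}[label=\rm(\roman*)]
\item $Z$ is a union of at most $h$ edge-disjoint noncontractible cycles and has at least $|Z|-h$ nodes.
\item $\gamma(W)\le |Z|/4+O(h)$.
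\item Every ball of radius $\rho$ contains at most $6h^2\rho$ nodes of $Z$.
\item All but $O(h^3\rho)$ nodes of $Z$ are $\rho$-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
By minimality, no nonempty even subgraph of $Z$ is null-homologous. So the cycle space of $Z$ has dimension at most $h$, which gives (i).

For (ii), regard $Z$ as a pattern and shorten its seams as long as possible. The resulting pattern has $O(h)$ edges. Its regions are orientable and have total genus at most $h/2$. Attaching each corner with a separate handle shows that its genus is $O(h)$. Each shortening removes four edges, so Lemma~\ref{lm-shorten} gives $\gamma(W)\le\gamma(Z)\le|Z|/4+O(h)$.

If a cycle of $Z$ had more than $(h+1)(2\rho+1)$ nodes in a ball of radius $\rho$, it would contain $h+1$ edge-disjoint paths of length greater than $2\rho$ with ends in the ball. This contradicts Lemma~\ref{lm-exchange}(i), and (iii) follows.

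For (iv), take a maximal family of disjoint noncontractible cycles of length at most $2\rho+1$. If $v$ is not $\rho$-flat, then its ball contains such a cycle by Lemma~\ref{lm-standard}(i), and hence meets a member of the family. By Lemma~\ref{lm-standard}(ii), the node $v$ lies in one of at most $3h$ annuli bounded by members of the family, or within distance $\rho$ of one of at most $7h$ fixed members. Lemma~\ref{lm-exchange}(ii) bounds the number of nodes of $Z$ of the first kind, and (iii) bounds the number of the second kind.
\end{proof}

\section{Independent rims in critical patterns}

The rim of a hole will play the role of a K-graph. It is essentially nonseparating in $X(W)$, and criticality prevents it from bounding a face.

\begin{lemma}
\label{lm-rims}
Let $W$ be critical and let $X(W)$ be optimally embedded in $S$. Let $M$ be a set of $2$-flat holes at pairwise distances greater than $4$. Then their rims are disjoint simple closed curves that are linearly independent in $H_1(S)$. In particular, $|M|\le2\gamma(W)$.
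\end{lemma}

\begin{proof}
The rims are disjoint, and they are simple by Corollary~\ref{cr-critical}(ii). If they are dependent, we may assume, after passing to a nonempty subset, that their sum is null-homologous. Let $J$ be the set of joints adjacent to $M$. A region bounded by a $4$-cycle through a hole of $M$ will be called a \df{digon}. Let $X^\circ$ be obtained from $X(W)$ by removing the rims of $M$ and the digons. We claim that $X^\circ$ is connected.

Consider a hole $y\notin M$. All its neighbors in $J$ are adjacent to a single hole $x\in M$. By Corollary~\ref{cr-critical}(ii), any two edges from $y$ to $J$ lie on the boundary of a digon at $x$. There cannot be three such edges, since the three resulting digons would form a sphere. For $x\in M$, let $Q_x$ be the union of the edges at $x$ and the closed digons at $x$. It follows that the sets $Q_x$ are disjoint and contractible, so their complement in $\Sigma$ is connected.

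Join two points of $X^\circ$ by a curve in this complement that avoids the nodes. If the curve crosses an edge $yu$ with $u\in J$, then this is the only edge from $y$ to $J$, and we reroute the curve around $y$ the other way. Every remaining crossing is with an edge whose joint is not in $J$, and it can be replaced by a passage through that joint. This proves the claim.

The rims of $M$ divide $S$ into two parts, each rim bordering both. By the claim, $X^\circ$ lies in one of them. Redraw every digon in the same part, as a thin strip along its arc of the rim. Now cap all the rims. This embeds $X(W-M)$ without increasing the genus, contrary to criticality.
\end{proof}

\section{Strips}

A \df{strip} of \df{width} $\rho\ge1$ in $W$ is a closed disk $\Delta$ together with the following data. There are disjoint paths $\eta_1,\eta_2$ of $W$, each with at most $\rho$ edges. There are paths $\alpha,\beta$ of $W\cap\Delta$ that join the ends of $\eta_1$ to the ends of $\eta_2$ and are internally disjoint from both. The boundary of $\Delta$ consists of $\eta_1$, $\eta_2$ and two arcs $\alpha^+,\beta^+$ that closely follow $\alpha$ and $\beta$. The interiors of these arcs, and the open disks between them and $\alpha,\beta$, are disjoint from $W$. The paths $\alpha$ and $\beta$ may share nodes and edges. The \df{length} of the strip is the distance from $\eta_1$ to $\eta_2$ in $W\cap\Delta$.

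We use a ladder as a planar base of the strip and examine where its bridges can be placed.

\begin{lemma}
\label{lm-strip}
There is an absolute constant $\lambda$ with the following property. Suppose that a critical pattern $W$ has a strip of width $\rho$ and length at least $\lambda\rho$, and that all holes on $\alpha\cup\beta$ are $2$-flat. Then $W$ has a seam with three joints.
\end{lemma}

\begin{proof}
Embed $X=X(W)$ optimally in $S$. Let $A$ be the part of $X$ between $\alpha$ and $\alpha^+$, and define $B$ from $\beta$ in the same way. We picture $A$ at the top of the strip and $B$ at the bottom.

Let $\tau$ be a path in $W\cap\Delta$ from $\eta_1$ to $\eta_2$, internally disjoint from both, with the least number $m$ of joints. By Menger's theorem there are $m$ disjoint arcs in $X\cap\Delta$ from $A$ to $B$, each containing exactly one joint of $\tau$. We may assume that each arc starts at a joint of $\alpha$, ends at a joint of $\beta$, and has no other point in $A\cup B$. We may also assume that it meets the rims only in joints. An arc may be a single point.

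Discard the $O(\rho)$ arcs that meet $\eta_1\cup\eta_2$, and call the remaining ones \df{rungs} $P_1,P_2,\dots$, in their order along the strip. Let $L$ be the union of $A$, $B$ and the rungs. The part of $\Delta$ between $P_i$ and $P_{i+1}$ is \df{cell} $i$. By Corollary~\ref{cr-critical}(iii), $\alpha$ and $\beta$ are shortest paths between their ends in $W\cap\Delta$. So each has at most $m+O(\rho)$ joints. Hence all but $O(\rho)$ cells are \df{regular}, meaning that the ends of $P_i$ and $P_{i+1}$ are consecutive joints on both $\alpha$ and $\beta$. For a regular cell, let $x_i\in\alpha$ and $y_i\in\beta$ be the holes between these joints.

\medskip\noindent{\bf Step 1: Many consecutive cells add no genus.}
Let $X_0$ be the union of $L$ and the part of $X$ outside the interior of $\Delta$. Let $W_1\subseteq W$ be obtained by erasing everything in the interior of $\Delta$ except $\tau$. Starting from an embedding of $X_0$ of genus $\gen(X_0)$, extend $A$ and $B$ by fingers along the rungs until they meet at the joints of $\tau$. This gives $X(W_1)$ with $O(\rho)$ corners detached, namely corners at the joints of $\eta_1\cup\eta_2$ and at the joints of $\tau$ on discarded arcs. Therefore
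\[
\gen(X)=\gamma(W)\le\gamma(W_1)\le\gen(X_0)+O(\rho).
\]

Add the contents of the cells to $X_0$, one cell at a time. The value of $\gen$ increases only $O(\rho)$ times. If $\lambda$ is large enough, there are $50$ consecutive regular cells during whose addition it stays constant. Let $X'$ and $X''$ be the components containing $L$ before and after these cells are added. Let $S'$ be obtained from a regular neighborhood of $X''$ by closing its boundary components with disks. Since $\gen(X')=\gen(X'')$, all faces of $X'$ in $S'$ are disks. From now on we ignore the first three and the last three of the $50$ cells.

A \df{piece} of cell $i$ is the closure of a component of $X\setminus L$ lying in this cell. It is attached only to $P_i\cup P_{i+1}$, and in $S'$ it lies in one face of $X'$. We shall use the following observation.

\begin{enumerate}[label=($*$)]
\item Let $D$ be a face of $X'$ in $S'$, or a disk cut off from such a face by an arc in a piece of cell $i$. Suppose that the part of $\partial D$ in $X'$ lies on the boundary of cell $i$. Then $\partial D$ is null-homologous in $S$.
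\end{enumerate}

Indeed, $D$ is made of parts of $X''$ and of faces of $X''$ that are incident only with cells $i-1$, $i$ and $i+1$. Around these cells $X$ coincides with $X''$, so the boundaries of those faces also bound faces of $X$ in $S$.

The rim of $x_i$ is a simple closed curve in cell $i$. It consists of a segment of $\partial A$, some arcs in pieces that return to the rung on which they start, and one further arc from $P_i$ to $P_{i+1}$. Call the cell \df{open} if $x_i=y_i$. In that case the further arc is a segment of $\partial B$. Otherwise it lies in a piece $T_i$, which is the topmost piece attached to both rungs. Similarly, the rim of $y_i$ then determines the bottommost such piece $T_i'$.

\medskip\noindent{\bf Step 2: The ladder is twisted.}
Suppose that the orientations induced by $S$ on $A$ and $B$ agree in $\Delta$. Then the boundary of each cell bounds a face of $X'$. A piece attached to both rungs of its cell lies in this face, and any other piece lies on one side of its rung. So the rim of $x_i$ is a sum of curves to which ($*$) applies. This contradicts Lemma~\ref{lm-rims}. Hence the orientations disagree.

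The faces of $X'$ therefore run along the ladder in two zigzags. Let $U_i$ be the facial subwalk that goes up $P_i$, along $A$, and down $P_{i+1}$. Let $V_i$ be the one that goes down $P_i$, along $B$, and up $P_{i+1}$. One side of $P_{i+1}$ belongs to both $V_i$ and $U_{i+1}$, and the other side belongs to both $U_i$ and $V_{i+1}$. A piece of cell $i$ is \df{upper} if all its attachments are on $U_i$, \df{lower} if they are all on $V_i$, and \df{mixed} otherwise.

If a mixed piece exists, then the two zigzags lie on the same face. Both contain segments of $\partial A$, so the boundary of this face traverses both in the same direction along the strip. Thus mixed pieces in cells $i$ and $j\ge i+2$ would have interlaced attachments on a disk, which is impossible. Consequently there are $20$ consecutive cells without mixed pieces. We restrict our attention to them.

\medskip\noindent{\bf Step 3: Open cells are frequent.}
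Suppose that cell $i$ is not open. If $T_i$ were upper, then the rim of $x_i$ would again be a sum of curves to which ($*$) applies. So $T_i$ is lower. By symmetry $T_i'$ is upper, and in particular $T_i\ne T_i'$.

On each of the two rungs, every attachment of $T_i$ is at least as high as every attachment of $T_i'$. Suppose that on each rung all these attachments coincide. The two common points are joints, and with $x_i$ and $y_i$ they form a $4$-cycle that encloses both $T_i$ and $T_i'$. This contradicts Corollary~\ref{cr-critical}(ii). So on one of the rungs, say $P_{i+1}$, an attachment $a$ of $T_i$ is strictly higher than an attachment $a'$ of $T_i'$.

We claim that cell $i+1$ is open, provided it is among the $20$ cells. Otherwise, let $b$ and $b'$ be attachments of $T_{i+1}$ and $T_{i+1}'$ on $P_{i+1}$. Ordering the points of this rung by height, we have $b'\le b$. The pieces $T_i$ and $T'_{i+1}$ lie in one face, along $V_i$ and $U_{i+1}$, and they do not cross. Hence $a\le b'$. In the same way, $T_i'$ and $T_{i+1}$ give $b\le a'$. Together these yield $a\le a'$, a contradiction.

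So each of the $18$ inner cells is open or has an open neighbor. In particular, there are open cells $i$ and $j\ge i+3$. Both $\alpha$ and $\beta$ pass through $x_i$ and $x_j$. If they differed between these holes, then two of their subpaths would bound a disk, and by Corollary~\ref{cr-critical}(iii) each would be shorter than the other. So they coincide there. Their common subpath has $A$ on one side and $B$ on the other, and is therefore a seam with at least three joints.
\end{proof}

\section{Patterns without long seams}

By Lemma~\ref{lm-rims}, the flat part of a critical pattern is, on a coarse scale, not much larger than a shortest blockage. We use this to find a long strip along the blockage.

\begin{theorem}
\label{th-structure}
There is a function $f(h)=2^{O(h^2)}$ such that $w(W)\le f(h)$ for every critical pattern $W$ that has no seam with three joints.
\end{theorem}

\begin{proof}
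Take $\lambda$ from Lemma~\ref{lm-strip} to be a positive integer, and put
\[
\Lambda=4\lambda+6,\qquad q=6000\Lambda h^2,\qquad r_j=100\cdot4^j\quad(1\le j\le q),\qquad \ell=42\Lambda r_q.
\]
Let $Z$ be a shortest blockage. Suppose that $|Z|>Ch^3\ell$, where $C$ is a sufficiently large absolute constant. We shall find a strip that contradicts Lemma~\ref{lm-strip}.

Let $M$ be a maximal set of $2$-flat holes at pairwise distances greater than $4$. Lemmas~\ref{lm-rims} and~\ref{lm-blockage}(ii) give $|M|\le2\gamma(W)\le|Z|$. By Lemma~\ref{lm-blockage}(i) and (iv), at least $|Z|/2$ nodes of $Z$ are $4\ell$-flat. By Lemma~\ref{lm-blockage}(iii), each member of $M$ is within distance $3\ell$ of at most $18h^2\ell$ nodes of $Z$. Hence some $4\ell$-flat node $p_0$ of $Z$ has at most $36h^2\ell$ members of $M$ within distance $3\ell$. Every node of $W[p_0,2\ell]$ is within distance $5$ of $M$. It follows that
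\begin{equation}
\label{eq-packing}
\text{$W[p_0,2\ell]$ has at most $36h^2\ell$ nodes at pairwise distances greater than $10$.}
\end{equation}

A cycle of $Z$ through $p_0$ is noncontractible, so it leaves $W[p_0,4\ell]$. Let $P=p_0p_1\dots p_\ell$ be a subpath of this cycle. It is a shortest path in $W$, since a shortcut would be homologous to the corresponding subpath and would give a shorter blockage.

We claim that there are $r\in\{r_1,\dots,r_q\}$ and a subpath $I=p_a\dots p_b$ of length $\Lambda r$ in the middle third of $P$ with the following property: no node at distance exactly $r$ from $P$ is at distance $r$ from $I$.

Suppose not. For each $r=r_j$, choose at least $\ell/(7\Lambda r)$ such subpaths at pairwise distances at least $\Lambda r$. For each of them, take a node violating the property and a shortest path from it to the subpath. On this path select at least $r/22$ nodes, spaced $11$ apart, whose distances from $P$ lie in $(r/2,r]$. Over all $j$ we select at least $q\ell/(154\Lambda)>36h^2\ell$ nodes, and their pairwise distances exceed $10$. This contradicts \eqref{eq-packing} and proves the claim.

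Let $K$ be the subgraph induced by the nodes within distance $r$ of $I$. Define $E_1$ and $E_2$ in the same way from $p_a\dots p_{a+2r}$ and $p_{b-2r}\dots p_b$. These are connected subgraphs of $K$ of radius at most $2r$, and their distance is at least $(\Lambda-6)r$.

Suppose that $v\in K$ has a neighbor outside $K$. Then $v$ is at distance $r$ from $I$. By the claim, it is within distance $r$ of a node of $P$ outside $I$. Since $P$ is a shortest path, $v\in E_1\cup E_2$.

By flatness and Lemma~\ref{lm-standard}(i), $K$ lies in an open disk. Call the face of $K$ that is not contained in this disk its outer face. Any other face is enclosed by a fundamental cycle of a breadth-first spanning tree of $K$ rooted in the middle of $I$. Such a cycle has length at most $2\Lambda r$, so by Lemma~\ref{lm-exchange}(ii) the face contains at most $\Lambda r$ edges of $Z$. The two components of $P-V(K)$ are longer than this, so they lie in the outer face. Thus the boundary walk of the outer face meets both $E_1$ and $E_2$.

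Choose subwalks $\alpha$ from $E_1$ to $E_2$ and $\beta$ from $E_2$ to $E_1$ whose internal nodes avoid $E_1\cup E_2$. No edge of $W$ enters the outer face at these internal nodes. If $\alpha$ or $\beta$ repeated a node, then a curve following the resulting closed subwalk in the outer face would violate Corollary~\ref{cr-critical}(i). So both are paths. For $i=1,2$, join their ends by a path $\eta_i\subseteq E_i$ of length at most $4r$. Push $\alpha$ and $\beta$ slightly into the outer face to obtain $\alpha^+$ and $\beta^+$. These four curves bound a strip of width $4r$ and length at least $(\Lambda-6)r=\lambda\cdot4r$. All holes of $K$ are $2$-flat, so Lemma~\ref{lm-strip} gives a seam with three joints, a contradiction.

Hence $|Z|\le Ch^3\ell=2^{O(h^2)}$.
\end{proof}

\section{The genus of graphs in a fixed surface}

Throughout this section, $G$ is a connected simple graph cellularly embedded in $\Sigma$, and $\Gamma$ is its radial graph. Give the $i$th edge of $\Gamma$ the weight $1+2^{-i-1}$. Different edge sets have different weights. Thus any two nodes are joined by a unique \df{lightest path}, and this path is also a shortest one.

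Let $W$ be the lightest subgraph of $\Gamma$ without isolated nodes that satisfies $\gamma(W)=\gamma(G)$. This pattern is critical. Its seams need not be lightest paths, because a lighter path may run around a handle or through a crosscap. The next lemma shows that this happens only a bounded number of times.

\begin{lemma}
\label{lm-pieces}
Let $Z\subseteq W$ be a blockage with $|Z|\le w(\Gamma)+t$, where $t\ge1$. Let $\tau$ be a path in $Z$ whose internal nodes have degree $2$ in $W$. Then $\tau$ is a concatenation of $O(h^2t^2)$ lightest paths and single edges.
\end{lemma}

\begin{proof}
Repeatedly remove from $\tau$ the shortest initial segment that is not a lightest path. Each such segment is a lightest path followed by one edge, and it contains a minimal subpath that is not lightest. Let $\tau_1,\dots,\tau_N$ be these minimal subpaths, in their order along $\tau$. It suffices to bound $N$.

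Let $\tau_i$ run from $a_i$ to $b_i$, and let $\sigma_i$ be the lightest path with the same ends. By minimality, $c_i=\tau_i\cup\sigma_i$ is a cycle, and $|\sigma_i|\le|\tau_i|$. This cycle is noncontractible. Otherwise we could apply Lemma~\ref{lm-erase}(iii) to $W\cup\sigma_i$ and obtain a lighter pattern of genus at most $\gamma(W)$.

Keep only every $(t+2)$nd index. Any two remaining subpaths are then separated by more than $t$ edges of $\tau$. Suppose that $c_i$ and $c_j$ meet for remaining indices $i<j$. Going through a common node, we find
\[
\operatorname{dist}_\Gamma(a_i,a_j)+\operatorname{dist}_\Gamma(b_i,b_j)\le|\tau_i|+|\tau_j|.
\]
The corresponding distances along $\tau$ add up to more than $|\tau_i|+|\tau_j|+2t$. So some subpath of $\tau$ between $a_i$ and $b_j$ is longer by more than $t$ than the distance between its ends. Divide the remaining indices into $h+1$ consecutive blocks of nearly equal size. By Lemma~\ref{lm-exchange}(i), applied in $\Gamma$, the cycles of some block are pairwise disjoint.

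Apply Lemma~\ref{lm-standard}(ii) to this block. If a class lies in an annulus bounded by $c_i$ and $c_j$, then Lemma~\ref{lm-exchange}(ii) shows that the annulus contains at most $|\tau_i|+|\tau_j|+t$ edges of $Z$. It contains $\tau_i$ and $\tau_j$, so the class has at most $t$ other members. The block therefore has at most $h+3h(t+2)$ members, and $N=O(h^2t^2)$.
\end{proof}

A family $\T$ of pairwise disjoint lightest paths in $\Gamma$ is \df{admissible} if each member has holes as its ends and contains at least three joints. We construct a graph $G_\T$ with rigid vertices by performing the following steps for every member $\tau=x_0v_1x_1\dots v_mx_m$ of $\T$. Let $k\in\{1,2\}$ have the parity of $m$.
\begin{enumerate}[label=\rm(\arabic*)]
\item Split each vertex $v_j$ into $v_j'$ and $v_j''$, which receive the edges on the two respective sides of $\tau$.
\item Add a vertex $a$ adjacent to $v_1',\dots,v_m'$ and a vertex $b$ adjacent to $v_1'',\dots,v_m''$. Join $a$ and $b$ by $k$ edges $e_1,\dots,e_k$.
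\item Make $a$ rigid with the order $(av_1',\dots,av_m',e_k,\dots,e_1)$, and $b$ rigid with the order $(bv_1'',\dots,bv_m'',e_k,\dots,e_1)$.
\end{enumerate}
Let $s(\T)$ be the sum of the numbers $(m-k)/2$ over all members of $\T$.

\begin{theorem}
\label{th-formula}
There is a function $F(h)=2^{O(h^2)}$ with the following property. Every admissible family $\T$ satisfies
\[
\gamma(G)\le\gamma(G_\T)+s(\T),
\]
and equality holds for some admissible family with $|\T|\le F(h)$ and $\gamma(G_\T)\le F(h)$.
\end{theorem}

\begin{proof}
Consider an embedding of $G_\T$ and a member of $\T$. Expand $a$ and $b$ into disks. These disks behave as the sides of a seam with $k$ joints. By \eqref{eq-twist} and the remark on straight seams, we can extend $e_1,\dots,e_k$ to $m$ edges $e_1,\dots,e_m$, consecutive and in order on both disks, using at most $(m-k)/2$ new handles. Inside the disks, connect $av_j'$ and $bv_j''$ to $e_j$ by disjoint arcs. Contract the resulting paths from $v_j'$ to $v_j''$. Doing this for all members gives an embedding of $G$ and proves the inequality.

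To obtain equality, shorten the seams of $W$ as long as possible, and call the result $W'$. By Lemma~\ref{lm-shorten}, $W'$ is critical and there are at most $\gamma(G)$ shortenings. By Theorem~\ref{th-structure}, $W'$ has a blockage with at most $f(h)$ edges. Let $Z$ be the blockage of $W$ with the same point set. Lemma~\ref{lm-blockage}(ii), applied to $\Gamma$, gives
\[
|Z|\le f(h)+4\gamma(G)\le w(\Gamma)+f(h)+O(h).
\]
Moreover, $Z$ is a union of $O(f(h))$ edge-disjoint paths whose internal nodes have degree $2$ in $W$. By Lemma~\ref{lm-pieces}, these split into $2^{O(h^2)}$ lightest paths and single edges. Remove one or two edges at both ends of each of these paths, so that they become pairwise disjoint seams of $W$. Discard those with fewer than three joints. We obtain an admissible family $\T$ with
\[
|\T|=2^{O(h^2)}\qquad\text{and}\qquad s(\T)\ge|Z|/4-2^{O(h^2)}.
\]

Take an optimal embedding of $X(W)$. All members of $\T$ are twisted in it, by Lemma~\ref{lm-shorten}. In each member, unglue the last $m-k$ joints. By \eqref{eq-twist}, the resulting space embeds with genus $\gamma(G)-s(\T)$. This space contains $G_\T$ with the prescribed orders. Indeed, $G$ is drawn in $X(W)$. We slide $v_j'$ and $v_j''$ slightly into the two sides of the seam, draw $a$ and $b$ in the strips left free, and route $e_1,\dots,e_k$ through the remaining joints. Hence $\gamma(G_\T)\le\gamma(G)-s(\T)$, and equality holds. Finally,
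\[
\gamma(G_\T)=\gamma(G)-s(\T)\le w(\Gamma)/4+O(h)-|Z|/4+2^{O(h^2)}\le2^{O(h^2)}.\qedhere
\]
\end{proof}

We can now state the main result.

\begin{theorem}
\label{th-algorithm}
For every fixed $h$, there is a polynomial-time algorithm that, given a graph of Euler genus at most $h$, computes its genus and finds an orientable embedding of minimum genus. The degree of the polynomial is $2^{O(h^2)}$.
\end{theorem}

\begin{proof}
Loops and parallel edges do not affect the genus, and the genus is additive over components \cite{bhky}. So we may assume that the graph $G$ is simple and connected. By Theorem~\ref{th-mohar}, we can find an embedding of $G$ of minimum Euler genus, and such an embedding is cellular. If it is orientable, then it has minimum genus.

Otherwise, construct the radial graph $\Gamma$. Each lightest path is determined by its ends, so there are at most $|V(\Gamma)|^{2F(h)}$ admissible families with at most $F(h)$ members. For each of them, use Lemma~\ref{lm-rigid} to decide whether $\gamma(G_\T)\le F(h)$ and, if so, to compute $\gamma(G_\T)$ with an embedding. By Theorem~\ref{th-formula}, the least value of $\gamma(G_\T)+s(\T)$ found in this way equals $\gamma(G)$. The first paragraph of its proof converts the corresponding embedding of $G_\T$ into a minimum genus embedding of $G$.
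\end{proof}

\end{document}
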